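\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\lk}{lk}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tH}{\widetilde H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\renewcommand{\epsilon}{\varepsilon}

\title{Integer homology of random complexes with free involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Frick and Newman introduced a random simplicial complex $Z(n,p)$ with fundamental group $\Z/2\Z$. For $p=n^{-\alpha}$ and $1/(d+1)<\alpha<1/d$ we show that its double cover is $2d$-connected, and we find the sharp threshold for this property. This proves their conjectured random Borsuk--Ulam theorem, which we show is optimal. The method also gives the sharp threshold for vanishing of integer homology of random clique complexes, and it proves Kahle's Bouquet of Spheres conjecture. The group $H_{2d+2}$, previously asserted to vanish, is nonzero when $1/\alpha>d+\frac12+\frac1{2d+3}$. Under the opposite inequality $Z(n,p)$ is homotopy equivalent to a wedge of $\R P^{2d+1}$ and $(2d+1)$-spheres.
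\end{abstract}

\maketitle

\section{Introduction}

Sparse random complexes tend to concentrate their homology in one critical dimension. For complexes built from a random graph this is well understood over the rationals, where Garland's method applies. Spectral arguments do not detect torsion, however, and over the integers the known vanishing theorems stop at about half the critical dimension. We close this gap for the random clique complex $X(n,p)$ and for the model of Frick and Newman~\cite{FN}.

Call two cliques of a graph $G$ \emph{separated} if they are disjoint and no edge joins them. The faces of the complex $Z(G)$ are the unions of two separated, possibly empty, cliques. Ordering the two cliques gives a double cover $\tZ(G)$ with a free involution~$\iota$. For $G\sim G(n,p)$ these complexes are denoted by $Z(n,p)$ and $\tZ(2n,p)$.

For $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$, the main theorem of~\cite{FN} gives $\pi_1(Z)=\Z/2\Z$, $\pi_k(Z)=0$ for $2\le k\le d$, $\pi_k(Z)\otimes\Q=0$ for $d<k\le 2d-2$, and $H_{2d+1}(Z)\neq0$. Frick and Newman ask whether rational vanishing extends to dimension $2d-1$ and whether it holds integrally. Both answers are positive. Put
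\[\rho_d=d+\frac12+\frac1{2d+3}.\]

\begin{theorem}\label{main}
Fix $d\ge1$ and $1/(d+1)<\alpha<1/d$, and let $Z\sim Z(n,n^{-\alpha})$. Then the following statements hold with high probability.
\begin{enumerate}
\item $\pi_1(Z)=\Z/2\Z$, and $\pi_k(Z)=0$ for $2\le k\le 2d$.
\item $\pi_{2d+1}(Z)\ne0$ and $H_{2d+1}(Z)\neq0$.
\item $H_k(Z)=0$ for $k\ge 2d+3$.
\item If $\alpha<1/\rho_d$, then $H_{2d+2}(Z)\ne0$.
\item If $\alpha>1/\rho_d$, then $Z\simeq\R P^{2d+1}\vee S^{2d+1}\vee\dots\vee S^{2d+1}$. In particular $H_{2d+2}(Z)=0$.
\end{enumerate}
\end{theorem}

Part (4) corrects \cite[Theorem~1(5)]{FN}, which asserts that $H_k(Z)=0$ for all $k\ge2d+2$. For instance, $H_4(Z)\ne0$ when $1/2<\alpha<10/17$. Section~\ref{sec:top} explains the discrepancy.

The double cover becomes $2d$-connected at a sharp threshold.

\begin{theorem}\label{sharpZ}
Fix $d\ge1$ and $\epsilon>0$. Let $p\le1/2$ and $\tZ\sim\tZ(2n,p)$.
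\begin{enumerate}
\item If $np^d\ge(\frac{d+1}2+\epsilon)\log n$, then with high probability $\tZ$ is $2d$-connected.
\item If $1\le np^d\le(\frac{d+1}2-\epsilon)\log n$, then with high probability $H_{2d-1}(\tZ)\ne0$.
\end{enumerate}
\end{theorem}

For $X\sim X(n,p)$, Kahle~\cite{Kahle14} found the sharp threshold for $H_{d-1}(X;\Q)=0$; see Roy and Yogeshwaran~\cite{RY} for the critical window. DeMarco, Hamm and Kahn~\cite{DHK} found the threshold for $H_1(X;\Z/2\Z)=0$. With integer coefficients the best earlier result known to us requires $p$ to exceed $n^{-1/(2d-1)}$~\cite{Kahle09}. We show that the integer and rational thresholds agree. Part (3) below is the Bouquet of Spheres conjecture~\cite{Kahle14,KahleSurvey}, in the form discussed in~\cite{FN}.

\begin{theorem}\label{sharpX}
Fix $d\ge2$. Let $p\le 1/2$, $X\sim X(n,p)$, and $\ell_d=\frac{d+1}2\log n+\frac{d-1}2\log\log n$. Then the following statements hold with high probability.
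\begin{enumerate}
\item If $np^d\ge\ell_d+\omega(1)$, then $\tH_k(X;\Z)=0$ for all $k\le d-1$.
\item If $1\le np^d\le\ell_d-\omega(1)$, then $H_{d-1}(X;\Z)\ne0$.
\item If $d\ge3$ and $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$ fixed, then $X$ is homotopy equivalent to a wedge of $d$-spheres.
\end{enumerate}
\end{theorem}

Part (2) is essentially in~\cite{Kahle14} and is included for comparison.

Frick and Newman proved a Borsuk--Ulam theorem for maps $\tZ\to\R^{d+1}$ and conjectured that it holds for maps to $\R^{2d+1}$ \cite[Conjecture~4]{FN}. Their conjecture is true and best possible.

\begin{theorem}\label{BU}
Fix $d\ge1$ and $1/(d+1)<\alpha<1/d$, and let $\tZ\sim\tZ(2n,n^{-\alpha})$. With high probability every continuous map $\tZ\to\R^{2d+1}$ identifies some pair $x,\iota(x)$, and some continuous map $\tZ\to\R^{2d+2}$ identifies no such pair.
\end{theorem}

\begin{corollary}\label{radon}
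For the same $d$ and $\alpha$, with high probability every continuous map from $X\sim X(n,n^{-\alpha})$ to $\R^{2d}$ sends two separated cliques to intersecting sets.
\end{corollary}

This was known for linear maps to $\R^d$ \cite[Corollary~5]{FN}.

Our vanishing results rest on the following idea. A new vertex kills the cycles supported on its neighborhood. Independent neighborhoods have small intersections, which is why nerve arguments lose half of the dimensions. We instead apply the nerve lemma to roughly $p^{-d}$ \emph{correlated} sets with large intersections, each of which is distributed like a neighborhood. Together they carry all cycles. By linearity of expectation, one neighborhood then kills roughly a $p^d$ fraction of whatever homology is left, so $n$ independent neighborhoods kill all of it.

\subsection{Organization of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:trunc} contain standard tools and the complexes on which we induct. Section~\ref{sec:vanish} proves the basic vanishing theorem. Section~\ref{sec:top} treats high dimensions and finishes the proofs of Theorems~\ref{main} and~\ref{sharpX}(3). Section~\ref{sec:BU} proves Theorem~\ref{BU}. The sharp thresholds need a refinement of the vanishing argument, given in Section~\ref{sec:sharp}. Section~\ref{sec:open} lists what remains open.

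\section{Preliminaries}\label{sec:prelim}

Let $G\sim G(n,p)$ have vertex set $V=[n]$. An $a$-clique has $a$ vertices, and the empty set is a clique. We write $N(v)$ for the neighborhood of a vertex. For a set $Y$ of vertices, $N[Y]$ is the union of $Y$ and all $N(v)$ with $v\in Y$, and $\Gamma(Y)$ is the set of common neighbors of~$Y$. The flag complex of a graph $H$ is~$\overline H$.

A set is \emph{$q$-random} if it contains each vertex independently with probability~$q$. An event has \emph{high probability} if it fails with probability $o(1)$, and \emph{overwhelming probability} if it fails with probability $n^{-\omega(1)}$. Bounds of the second kind are uniform in the vertex sets involved, and we take union bounds over polynomially many such events without comment. We use Chernoff bounds freely, including this consequence:
\begin{equation}\label{tail}
\text{for $\kappa'>\kappa>0$ there is $\delta>0$ such that }\ \Pr(\xi<\delta\log n)=o(n^{-\kappa})
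\end{equation}
for every binomial variable $\xi$ of mean at least $\kappa'\log n$.

Homology has integer coefficients unless stated otherwise, and $\F$ denotes a field. Every complex contains the empty face, and $\tH_{-1}(\{\emptyset\})=\Z$. A complex is \emph{$k$-acyclic} if $\tH_i=0$ for $i\le k$. For a vertex $v$ of $K$ we have $H_i(K,K-v)\cong\tH_{i-1}(\lk v)$. The next three lemmas are standard.

\begin{lemma}\label{nerve}
Let $K$ be the union of subcomplexes $L_1,\dots,L_s$. Suppose that $\bigcap_{i\in I}L_i$ is $(k-1)$-acyclic whenever $1\le|I|\le k+2$. Then $K$ is $(k-1)$-acyclic and the images of the groups $\tH_k(L_i)$ generate $\tH_k(K)$.
\end{lemma}
\begin{proof}
The Mayer--Vietoris spectral sequence has $E^1_{j,q}=\bigoplus_{|I|=j+1}\tH_q(\bigcap_{i\in I}L_i)$ for $j\ge0$ and $q\ge-1$. In total degree at most $k$ only $E^1_{0,k}$ can be nonzero.
\end{proof}

Given $\F$, call a complex \emph{$j$-minimal} if it has $\tH_j(\,\cdot\,;\F)\ne0$ and no proper induced subcomplex does.

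\begin{lemma}[see \cite{Kahle09}]\label{flag}
A flag complex with $\tH_j(\,\cdot\,;\F)\ne0$ has at least $2j+2$ vertices, with equality only for the boundary of a cross-polytope. In a $j$-minimal flag complex every vertex link has $\tH_{j-1}(\,\cdot\,;\F)\neq0$, so every degree is at least~$2j$.
\end{lemma}
\begin{proof}
The exact sequence of $(K,K-v)$ gives the claim on links, and induction on $j$ gives the degree bound. A $j$-minimal complex is not a cone, so each of its vertices also has a non-neighbor. The first claim follows.
\end{proof}

Spheres always carry the antipodal action. Let $\Lambda=\Z[\Z/2\Z]$.

\begin{lemma}\label{obstruction}
Let $m\ge2$, and let $\Delta$ be a finite complex with a free involution $\iota$ such that $H_j(\Delta;\F)=0$ for all $j>m$ and all~$\F$. Then $H_j(\Delta/\iota)=0$ for $j>m$, there is an equivariant map $\Delta\to S^m$, and any two equivariant maps $\Delta\to S^{m+1}$ are equivariantly homotopic.
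\end{lemma}
\begin{proof}
For $j>m$ we have $H^j(\Delta/\iota;\Lambda)\cong H^j(\Delta;\Z)=0$. Every $\Lambda$-module is a quotient of a free one, so by downward induction on $j$ the same vanishing holds with coefficients in any $\Lambda$-module. Now apply universal coefficients and obstruction theory.
\end{proof}

\section{Truncations of the random model}\label{sec:trunc}

The complex $\tZ(G)$ has vertices $v^+$ and $v^-$ for $v\in V$, and a face $\sigma*\tau=\sigma^+\cup\tau^-$ for each ordered pair of separated cliques. It is a flag complex, and $\iota$ exchanges the signs. The following subcomplexes are close to the complexes $\Pi_{k,\ell}$ of~\cite{FN}.

\begin{definition}
For integers $a,b\ge-1$ and sets $A,B\subseteq V$, not necessarily disjoint, let $J_{a,b}(A,B)$ consist of the faces $\sigma*\tau$ of $\tZ(G)$ with $\sigma\subseteq A$, $\tau\subseteq B$, $|\sigma|\le a+1$ and $|\tau|\le b+1$. Put $X_b(B)=J_{-1,b}(\emptyset,B)$, the $b$-skeleton of $\overline{G[B]}$.
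\end{definition}

The link of $v^+$ in $J_{a,b}(A,B)$ is $J_{a-1,b}(A\cap N(v),B\setminus N[v])$, and symmetrically for~$v^-$. The complex $J_{a,b}(A,B)$ depends only on $G[A\cup B]$. Hence results for fixed $A,B$ also apply, by conditioning, to sets determined by auxiliary randomness and by the edges at fixed vertices outside $A\cup B$.

We will prove that $J_{a,b}(A,B)$ is $(a+b)$-acyclic by holding some vertices in reserve. For $a\ge0$ and $R\subseteq A$ put $k=a+b$, $A'=A\setminus R$, $B'=B\setminus R$, $U=A'\cup B'$, and
\begin{equation}\label{setup}
J=J_{a,b}(A,B),\quad J'=J_{a,b}(A',B'),\quad K=J_{a-1,b}(A',B'),\quad L(T)=J_{a-1,b}(A'\cap T,B'\setminus T).
\end{equation}
For $v\in R$ the complex $L(N(v))$ lies in the link of $v^+$, so its reduced homology maps to zero in~$J$. Given $G[U]$, the complexes $L(N(v))$ for $v\in R$ are independent copies of $L(T)$ with $T$ a $p$-random set.

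The first step of the next proof is a form of the gluing argument in \cite[Section~6]{FN}.

\begin{lemma}\label{reduce}
Build $J$ from $J'$ by adding the missing vertices in a fixed order. Consider the conditions
\begin{enumerate}
\item $X_b(B'\setminus N[\sigma])$ is $(b-1)$-acyclic for every $(a+1)$-clique $\sigma\subseteq A'$;
\item $K$ is $(k-1)$-acyclic, and so is the link of each vertex at the moment it is added.
\end{enumerate}
Under (1) the map $\tH_k(K)\to\tH_k(J')$ is onto. Under (1) and (2), $J$ is $(k-1)$-acyclic and $\tH_k(J')\to\tH_k(J)$ is onto.
\end{lemma}
\begin{proof}
We have $H_i(J',K)\cong\bigoplus_\sigma\tH_{i-a-1}(X_b(B'\setminus N[\sigma]))$, which vanishes for $i\le k$ by (1). The condition on links gives $H_i(J,J')=0$ for $i\le k$.
\end{proof}

\section{Vanishing of the homotopy groups}\label{sec:vanish}

\begin{definition}
Fix $k$ and a complex $\Delta$. Let $\varphi$ be a homomorphism from $\tH_k(\Delta)$ to a vector space over any field. For a subcomplex $L$, let $r_\varphi(L)$ be the dimension of the span of the image of $\tH_k(L)$. A random subcomplex $L$ has \emph{yield at least $\lambda$ in $\Delta$} if $\E\, r_\varphi(L)\ge\lambda\, r_\varphi(\Delta)$ for every~$\varphi$.
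\end{definition}

To pass from fields to $\Z$ we bound the number of relevant primes, as Hoffman, Kahle and Paquette~\cite{HKP} did for the Linial--Meshulam model.

\begin{lemma}\label{yield}
Let $\Delta$ have at most $2n$ vertices, and let $L_1,\dots,L_m$ be independent random subcomplexes of yield at least $\lambda\in(0,1]$, where $m\le n$. If $\lambda m=\omega(\log n)$, then with overwhelming probability the images of the $\tH_k(L_i)$ generate $\tH_k(\Delta)$.
\end{lemma}
\begin{proof}
Let $Q_j$ be the quotient of $\tH_k(\Delta)$ by the first $j$ images. Taking for $\varphi$ the map to $Q_j\otimes\F$ gives
\[\E\bigl[\dim(Q_{j+1}\otimes\F)\mid L_1,\dots,L_j\bigr]\le(1-\lambda)\dim(Q_j\otimes\F).\]
So, whatever the past, $h=\lfloor m/2\rfloor$ further steps reduce this dimension to zero except with probability $n^{O(1)}e^{-\lambda h}=n^{-\omega(1)}$, uniformly in~$\F$.

Taking $\F=\Q$ shows that $Q_h$ is finite with overwhelming probability. It then embeds in the torsion of $\tH_k$ of the complex obtained from $\Delta$ by coning off $L_1,\dots,L_h$. The order of that torsion group divides a nonzero minor of a boundary matrix, so it is at most $\exp(n^{O(1)})$ by Hadamard's inequality. Thus $|Q_h|$ has $n^{O(1)}$ prime divisors. A union bound over the corresponding prime fields gives $Q_{2h}=0$.
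\end{proof}

\begin{theorem}\label{coarse}
Fix $a,b\ge-1$ and $c>0$, and let $1/n\le p\le1/2$. Let $A,B\subseteq V$ satisfy $|A|p^a\ge c\log^4n$ if $a\ge0$, and $|B|p^b\ge c\log^4n$ if $b\ge0$. Then with overwhelming probability $J_{a,b}(A,B)$ is $(a+b)$-acyclic.
\end{theorem}
\begin{proof}
We induct on $a+b$, for all $c$ at once. The case $a=b=-1$ is vacuous, so by symmetry assume $a\ge0$. Let $R$ contain half, rounded down, of each of $A\cap B$ and $A\setminus B$, and use the notation~\eqref{setup}. Then $|R|\ge|A|/3$, $|A'|\ge|A|/2$ and $|B'|\ge|B|/2$. With overwhelming probability the complexes in conditions (1) and (2) of Lemma~\ref{reduce} meet the size requirements of the inductive hypothesis, so both conditions hold. It remains to show that the groups $\tH_k(L(N(v)))$, $v\in R$, generate $\tH_k(K)$.

Let $s=\lceil p^{-a}\log^2n\rceil$. Independently of $G$, choose a $p$-random set~$W$. Given $W$, choose $T_1,\dots,T_s$ by putting each vertex in each $T_i$ independently, with probability $1/2$ for vertices of $W$ and $p/(2-2p)$ for the others. Each $T_i$ on its own is $p$-random.

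Given $G$ and $W$, a face of $K$ lies in each $L(T_i)$ independently with probability at least $(p/2)^a2^{-b-1}$. So the $L(T_i)$ cover $K$ with overwhelming probability. For $1\le|I|\le k+2$ we have
\begin{equation}\label{inter}
\bigcap_{i\in I}L(T_i)=J_{a-1,b}\Bigl(A'\cap\bigcap_{i\in I}T_i,\ B'\setminus\bigcup_{i\in I}T_i\Bigr).
\end{equation}
Independently of the other vertices, a vertex lies in $\bigcap_I T_i$ with probability at least $2^{-k-2}p$ and outside $\bigcup_IT_i$ with probability at least $2^{-k-2}$. By induction all complexes~\eqref{inter} are $(k-1)$-acyclic with overwhelming probability. By Lemma~\ref{nerve} the $\tH_k(L(T_i))$ then generate $\tH_k(K)$.

By Markov's inequality, with overwhelming probability $G[U]$ is such that this last event has conditional probability at least $1/2$. For such $G[U]$ and every $\varphi$,
\[s\,\E\, r_\varphi(L(T_1))=\E\sum_{i=1}^s r_\varphi(L(T_i))\ge\tfrac12 r_\varphi(K).\]
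Hence each $L(N(v))$ has yield at least $1/(2s)$ in~$K$. As $|R|/s=\Omega(\log^2n)$, Lemma~\ref{yield} finishes the proof.
\end{proof}

\begin{lemma}\label{assemble}
Let $d\ge1$, $1/n\le p\le1/2$ and $np^{d-1}\ge\log^4n$. With overwhelming probability the following implication holds. If $J_{d,d}(V,V)$ is $2d$-acyclic and $X_1(V\setminus N[Y])$ is $0$-acyclic whenever $|Y|\le3$, then $\tZ(G)$ is $2d$-connected.
\end{lemma}
\begin{proof}
A face of the skeleton $\tZ^{(2d+1)}$ outside $J_{d,d}(V,V)$ has exactly one side $\sigma$ with $|\sigma|\ge d+2$. Filter the relative chain complex by~$|\sigma|$. The quotients are sums of augmented chain complexes of $X_{2d+1-|\sigma|}(V\setminus N[\sigma])$, shifted up by~$|\sigma|$. By Theorem~\ref{coarse} they have no homology in degrees at most~$2d$. So $\tZ$ is $2d$-acyclic.

Every edge $u^+v^+$ spans a triangle with a minus vertex, so every loop can be moved into $J_{0,1}(V,V)$. This complex is covered by the stars of its plus vertices. The stars are contractible, and any two or three of them meet in a nonempty connected graph $X_1(V\setminus N[Y])$. By \cite[Theorem~6]{Bjorner}, a cover by simply connected subcomplexes with connected pairwise intersections has a nerve with the same fundamental group. Our nerve has a complete $2$-skeleton, so $\tZ$ is simply connected. Now apply the Hurewicz theorem.
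\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
By Theorem~\ref{coarse} and Lemma~\ref{assemble}, $\tZ$ is $2d$-connected with overwhelming probability whenever $np^d\ge\log^4n$ and $p\le1/2$. It is then the universal cover of~$Z$.
\end{proof}

\section{Homology at and above dimension $2d+1$}\label{sec:top}

In this section and the next, $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
We count faces, as in~\cite{FN}. Let $\mu_j$ be the expected number of $j$-cliques and put $\mu=\mu_{d+1}$. Since $\mu_{j+1}/\mu_j=\Theta(np^j)$, we have $\mu_j=o(\mu)$ for fixed $j\ne d+1$. With high probability there are $(1+o(1))\mu$ cliques of size $d+1$, and all but $o(\mu^2)$ pairs of them are separated. So $\tZ$ has $(1+o(1))\mu^2$ faces of dimension $2d+1$ and $o(\mu^2)$ faces of dimensions $2d$ and $2d+2$. Thus $H_{2d+1}$ has positive rank for both $\tZ$ and~$Z$. Finally $\pi_{2d+1}(Z)\cong H_{2d+1}(\tZ)$ by part~(1).
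\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(4)]
Take two disjoint copies $O,O'$ of the complete multipartite graph with $d+1$ parts of size two. Join a new vertex $x$ to all of $O$, join a new vertex $y$ to all of $O'$, and add the edge~$xy$. Call this graph~$D$.

Split a unit weight on each edge between its ends. An edge from $\{x,y\}$ to $O\cup O'$ gives $\frac12+\frac1{2d+3}$ to its end in $O\cup O'$, and the other edges are split evenly. Every vertex receives exactly~$\rho_d$, so every subgraph with $v$ vertices has at most $\rho_dv$ edges. For $\alpha<1/\rho_d$ the second moment method \cite[Chapter~3]{JLR} therefore shows that the number of copies of $D$ in $G$ is asymptotic to its mean, which tends to infinity. A given copy fails to be induced, or has an outside vertex with $d+1$ neighbors in it, with probability $O(p+np^{d+1})=o(1)$. So with high probability some copy has neither defect.

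For this copy, the vertices $(O\cup\{x\})^+\cup(O'\cup\{y\})^-$ induce the boundary of a cross-polytope in $\tZ$, in which $x^+$ is opposite to~$y^-$. This is a $(2d+2)$-sphere, and it maps injectively to~$Z$. Consider a facet $(\sigma\cup\{x\})*\tau$ of it. We have $\Gamma(\sigma)=\{x\}$ and $\Gamma(\tau)=\{y\}$, and $y$ is adjacent to~$x$. So the facet is a maximal face of $\tZ$, and its image is maximal in~$Z$. Hence the sphere has infinite order in $H_{2d+2}(Z)$.
\end{proof}

The argument for $H_{2d+2}=0$ in \cite[Section~7]{FN} lifts an elementary collapse $(\sigma,\sigma\cup\{v\})$ of $\overline G$ to~$\tZ$. This fails when $\tau$ is separated from $\sigma$ but not from $v$, because then $\sigma*\tau$ is a face and $(\sigma\cup\{v\})*\tau$ is not. We give a different argument, which begins with the localization used for clique complexes by Kahle~\cite{Kahle09} and Malen~\cite{Malen}.

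A \emph{cluster} of a graph is a connected component of the inclusion poset of its cliques with at least $d+1$ vertices. Let $V(\cC)$ be the union of the members of a cluster~$\cC$. Connectedness gives the following property.
\begin{itemize}
\item[$(*)$] If $Y\subsetneq V(\cC)$ contains a member of $\cC$, then some vertex outside $Y$ forms a member of $\cC$ together with $d+1$ vertices of~$Y$.
\end{itemize}
So a cluster on at least $M$ vertices yields a subgraph with $M$ vertices and at least $(d+1)(M-d-1)$ edges. Fix $M$ so large that this exceeds $M/\alpha$. By the first moment method, with high probability every subgraph of $G$ with $v\le2M$ vertices has at most $v/\alpha<(d+1)v$ edges. \emph{We assume this until the end of Section~\ref{sec:BU}.} Then every cluster spans fewer than $M$ vertices, and every nonempty subgraph on at most $2M$ vertices has a vertex of degree at most $2d+1$.

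Let $\Delta_0(H)\subseteq\tZ(H)$ consist of the faces $\sigma*\tau$ with $\min(|\sigma|,|\tau|)\le d$.

\begin{lemma}\label{localize}
Let $H$ be an induced subgraph of $G$.
\begin{enumerate}
\item $H_j(\overline H;\F)=0$ for $j>d$.
\item $H_j(\Delta_0(H);\F)=0$ for $j>2d$.
\item If $k\ge2d+2$ and $H_k(\tZ(H);\F)\ne0$, then the same holds for an induced subgraph on at most $2M$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Above degree $d$ the homology of $\overline H$ equals its homology relative to the $(d-1)$-skeleton, which is a direct sum over clusters. The summand of $\cC$ also occurs for $H[V(\cC)]$. If it were nonzero, Lemma~\ref{flag} would give a subgraph on fewer than $M$ vertices with minimum degree at least $2d+2$.

(2) The faces with $|\sigma|,|\tau|\le d$ form a subcomplex of dimension at most $2d-1$. The relative chain complex is the sum of the part with $|\sigma|\le d<|\tau|$ and its mirror image. Filter the first part by~$|\sigma|$. The piece belonging to $\sigma$ is the chain complex of $\overline{H-N[\sigma]}$ relative to its $(d-1)$-skeleton, shifted up by~$|\sigma|$. By (1) it has no homology above degree~$2d$.

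(3) By (2), $H_k(\tZ(H);\F)\cong H_k(\tZ(H),\Delta_0(H);\F)$. The relative chain complex is a direct sum over ordered pairs of clusters, and the summand of $(\cC,\cC')$ also occurs for $H[V(\cC)\cup V(\cC')]$.
\end{proof}

A \emph{wheel} in $H$ is a set $Q\cup\{y\}$ such that $\emptyset\ne Q\subseteq N(y)$ and $H[Q]$ has minimum degree at least~$2d$. In the next two lemmas and in Section~\ref{sec:BU}, degrees and neighborhoods refer to~$H$.

\begin{lemma}\label{low}
Let $H$ be an induced subgraph of $G$ on at most $2M$ vertices, and let $\deg u\le2d+1$. Suppose that an induced subcomplex of the link of $u^+$ in $\tZ(H)$ has $H_j(\,\cdot\,;\F)\ne0$ for some $j\ge2d+1$. Then $j=\deg u=2d+1$, and the following hold.
\begin{enumerate}
\item There are $x\in N(u)$ and $y\notin N[u]$ with $N[u]\subseteq N[x]$, $N(y)\cap N[u]=\{x\}$ and $N[y]\not\subseteq N[x]$.
\item No vertex $u'\ne u$ has $N[u']=N[u]$.
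\item Some wheel is disjoint from $N[u]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta$ be a $j$-minimal induced subcomplex of the link. It has at most $2d+1$ plus vertices, so by Lemma~\ref{flag} it has minus vertices. Choose one, $v^-$, with at most $2d+1$ minus neighbors in~$\Delta$. Its link $P$ in $\Delta$ has at most $4d+2$ vertices, and $H_{j-1}(P;\F)\ne0$. By Lemma~\ref{flag}, $j=2d+1$ and $P$ is the boundary of a cross-polytope with $2d+1$ vertices of each sign. In particular its plus vertices are exactly $N(u)^+$.

As $2d+1$ is odd, some opposite pair of $P$ has the form $x^+,y^-$. Here $y\notin N[u]$, so $xy$ is an edge of~$H$. Both vertices are adjacent in $P$ to all remaining vertices of $P$, and $v\in N(y)\setminus N[x]$. This gives~(1). A vertex $u'$ as in (2) would make $P$ a cone with apex~$u'^+$.

For (3), add the missing edges between plus and minus vertices of $\Delta$ one at a time, passing to flag complexes. The final complex is a cone with apex~$x^+$. So some added edge $x_1^+y_1^-$ kills a class of degree $2d+1$, and its link has $H_{2d}(\,\cdot\,;\F)\ne0$. A $2d$-minimal induced subcomplex of this link has minimum degree at least $4d$ and at most $2d$ plus vertices. Its minus vertices form a wheel together with~$y_1$.
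\end{proof}

\begin{lemma}\label{upper}
If $k\ge2d+2$ and $H_k(\tZ(G);\F)\ne0$, then $k=2d+2$ and $\rho_d\le1/\alpha$.
\end{lemma}
\begin{proof}
By Lemma~\ref{localize} there is a $k$-minimal induced subcomplex whose underlying vertices induce a graph $H$ on at most $2M$ vertices. By Lemma~\ref{flag} and symmetry, Lemma~\ref{low} applies with $j=k-1$ to every vertex $u$ of $H$ of degree at most $2d+1$. Such a vertex exists, so $k=2d+2$ and $H$ has minimum degree $2d+1$.

Assign each $u$ of degree $2d+1$ to a vertex $x$ as in Lemma~\ref{low}(1). Then $\deg x\ge2d+2$. The corresponding $y$ is a neighbor of $x$ that is not assigned to~$x$. If $\deg x=2d+2$, then $N[x]=N[u]\cup\{y\}$. A second vertex $u'$ assigned to $x$ would then be non-adjacent to $y$ and so would satisfy $N[u']=N[u]$, contrary to Lemma~\ref{low}(2).

Group each vertex $x$ of degree at least $2d+2$ with the vertices assigned to it. The groups partition~$V(H)$. The group of $x$ has at most $\deg x$ members, and at most two if $\deg x=2d+2$. Its average degree therefore exceeds $2d+1$ by at least $1/2$ if $\deg x=2d+2$, and otherwise by at least
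\[\frac{\deg x-2d-1}{\deg x}\ge\frac2{2d+3}.\]
So $H$ has average degree at least $2\rho_d$, which forces $\rho_d\le1/\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3) and (5)]
Part (3) follows from Lemmas~\ref{upper} and~\ref{obstruction}.

Let $\alpha>1/\rho_d$ and $m=2d+1$. By part (1) and Lemma~\ref{upper}, the only nonzero reduced homology group of $\tZ$ is $P=H_m(\tZ)\cong\pi_m(\tZ)$, and it is free abelian. Every $\Lambda$-lattice is a sum of copies of $\Z$, the sign module, and $\Lambda$~\cite{Reiner}. The chain complex of $\tZ$ is finite and free over $\Lambda$, so Tate cohomology satisfies $\widehat H^{q}(\Z/2\Z;P)\cong\widehat H^{q-m-1}(\Z/2\Z;\Z)$. Since $m+1$ is even, it follows that $P=\Z e\oplus\Lambda^r$ with $e$ invariant.

There are equivariant maps $f\colon S^m\to\tZ$, by connectivity, and $g\colon\tZ\to S^m$, by Lemma~\ref{obstruction}. The class $f_*[S^m]$ is invariant, so it equals $te+(1+\iota)z$ for some $t\in\Z$ and $z\in P$. By Borsuk's theorem $g\circ f$ has odd degree, so $t$ is odd. Altering $f$ on two antipodal discs by the class $\frac{1-t}2e-z$, we arrange that $f_*[S^m]=e$. Now $f$ and a basis of $\Lambda^r$ define a map $\R P^m\vee\bigvee_rS^m\to Z$. It induces isomorphisms on $\pi_1$ and on the homology of universal covers, so it is a homotopy equivalence.
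\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharpX}(3)]
By Theorem~\ref{coarse} with $(a,b)=(d,-1)$, the complex $X$ is $(d-1)$-acyclic. By Lemma~\ref{localize}(1) it has no homology above degree $d$ over any field, so $H_d(X)$ is free and the higher groups vanish. For $\alpha<1/3$ it is simply connected with high probability \cite[Theorem~3.4]{Kahle09}. The Hurewicz and Whitehead theorems complete the proof.
\end{proof}

\section{An optimal random Borsuk--Ulam theorem}\label{sec:BU}

We use the standard test map~\cite{Matousek}. A continuous map $f\colon\overline H\to\R^j$ gives an equivariant map
\[h_f\colon\tZ(H)\to\R^{j+1},\qquad h_f\bigl(tx^++(1-t)y^-\bigr)=\bigl(2t-1,\ tf(x)-(1-t)f(y)\bigr).\]
It has a zero exactly when two separated cliques have intersecting images.

\begin{proof}[Proof of Theorem~\ref{BU} and Corollary~\ref{radon}]
Let $m=2d+1$. Since $\tZ$ is $2d$-connected, there is an equivariant map $S^m\to\tZ$. The classical Borsuk--Ulam theorem gives the first assertion, and applying that assertion to $h_f$ gives the corollary.

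For the second assertion we need an equivariant map $\tZ(G)\to S^m$. Suppose there is none, and let $H$ be a minimal induced subgraph for which $\tZ(H)$ has none.

We first show that one cluster spans~$H$. Let $\Delta_\cC(H)$ consist of $\Delta_0(H)$ and the faces with both sides in~$\cC$. Let $\Delta_{\ne}$ consist of $\Delta_0(H)$ and the faces with sides in different clusters. These complexes cover $\tZ(H)$ and meet pairwise in $\Delta_0(H)$.

Label a clique by itself if it has at most $d$ vertices and by its cluster otherwise, and order the labels linearly. The two sides of a nonempty face $\sigma*\tau$ of $\Delta_{\ne}$ have different labels. Send its barycenter to $\pm e_i\in\R^{2d+2}$, where $i=\min(|\sigma|,d+1)+\min(|\tau|,d+1)$ and the sign records which label is larger. Nested faces with the same $i$ have the same labels, so this defines an equivariant map $\Delta_{\ne}\to S^m$.

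By Lemmas~\ref{localize}(2) and~\ref{obstruction}, equivariant maps to $S^m$ on two complexes that meet in some $\Delta_0(H')$ can be glued after a homotopy. For $H'=H[V(\cC)]$, the complex $\Delta_\cC(H)$ is the union of $\Delta_0(H)$ and $\Delta_\cC(H')$ along $\Delta_0(H')$. If every such $H'$ were a proper subgraph, minimality and gluing would give an equivariant map on $\tZ(H)$. So $V(H)=V(\cC)$ for some~$\cC$, and $H$ has fewer than $M$ vertices.

Next, the link of every $u^+$ has homology in some degree at least $m$ over some field. Otherwise an equivariant map $\tZ(H-u)\to S^m$ would be null-homotopic on this link and would extend over the stars of $u^+$ and~$u^-$. By Lemma~\ref{low}, $H$ has minimum degree $2d+1$, and for each $u$ of this degree some wheel avoids~$N[u]$. Fix one such wheel $\Omega=Q\cup\{y\}$. If $d=1$, choose it so that $H[Q]$ is a cycle.

We claim that $\Omega$ contains a member of~$\cC$. Order $V(H)$ by starting with a $(d+1)$-clique of $\cC$ and applying $(*)$ repeatedly. The \emph{surplus} of a vertex added by $(*)$ is its number of earlier neighbors minus $d+1$. Surpluses are nonnegative, and their sum is less than $\binom{d+2}2$ because $|E(H)|<(d+1)|V(H)|$. For $1\le j\le d+1$, the $j$th last vertex of $\Omega$ has at least $2d+2-j$ earlier neighbors in~$\Omega$. If the claim fails, it also has an earlier neighbor outside $\Omega$, so its surplus is at least $d+2-j$. These numbers sum to $\binom{d+2}2$, a contradiction.

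We may therefore order $V(H)$ by starting with $\Omega$ and applying~$(*)$. As $\Omega$ spans at least $(d+1)(|\Omega|-1)$ edges, the surpluses now sum to at most~$d$. The last two vertices lie outside $\Omega$ and have surpluses at least $d-1$ and~$d$. This is impossible for $d\ge2$.

Let $d=1$. Then the last vertex $u$ has degree $3$, and every other vertex outside $\Omega$ has exactly two earlier neighbors, which are adjacent. So $\overline{H-u}$ arises from a disc or a tetrahedron by repeatedly attaching a triangle along one edge. Using thin triangles, we embed it linearly in~$\R^3$. The only nonempty set inducing minimum degree at least $3$ in $H-u$ is~$\Omega$. By Lemma~\ref{low}, $\Omega$ therefore avoids $N[u]$, and $N(u)=\{x,w,w'\}$ with $x$ adjacent to $w$ and~$w'$.

If $ww'$ is an edge, extend the embedding to $\overline H$ by a flat tetrahedron on the triangle $xww'$. Otherwise note that the link of $x\notin\Omega$ in $\overline{H-u}$ is a tree. On a small sphere around $x$, join the points corresponding to $w$ and $w'$ by a polygonal arc in the complement of this tree. Cone the arc to $x$, and continue with thin triangles along the edges $xw$ and~$xw'$. This attaches a disc along the path $wxw'$ and again embeds~$\overline H$. For the embedding $f\colon\overline H\to\R^3$, the map $h_f/\|h_f\|\colon\tZ(H)\to S^3$ is equivariant, a contradiction.
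\end{proof}

\section{Sharp thresholds for vanishing}\label{sec:sharp}

Near the threshold only a small fraction of the vertices can be held in reserve, so each of them must kill more homology. We gain this from the fact that almost all $d$-cliques have about $\log n$ common neighbors.

Fix $c,\kappa>0$ and a set $C\subseteq V$, and let $1/n\le p\le n^{-c}$. The next definition also involves a constant $\delta>0$ and a function $w\to\infty$ with $w\le\log n$. All of its conditions persist when $\delta$ and $w$ are decreased.

\begin{definition}
Let $a\ge-1$ and $A\subseteq V$. An $a$-clique in $A$ is \emph{heavy} if it has at least $\delta\log n$ common neighbors in $A\cap C$.
\begin{itemize}
\item $A$ is \emph{$a$-ample} if $a\le0$, or if $|A\cap C|p^a\ge(\kappa+\delta)\log n$ and $|A\setminus C|p^a\ge w$.
\item $A$ is \emph{nearly $a$-thick} if it contains at most $n^\kappa$ cliques with fewer than $a$ vertices, each of its $a$-cliques has a common neighbor in $A\cap C$, and none of its $(a+1)$-cliques contains two $a$-cliques that are not heavy.
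\item $A$ is \emph{$a$-thick} if in addition all its $a$-cliques are heavy.
\end{itemize}
Given $a$ and $b$, the pair $(A,B)$ is \emph{good} if $A$ is $a$-thick and $B$ is $b$-thick, or if $b=-1$ and $A$ is nearly $a$-thick.
\end{definition}

\begin{theorem}\label{fine}
Let $A$ be $a$-ample and $B$ be $b$-ample. Then the probability that $(A,B)$ is good and $J_{a,b}(A,B)$ is not $(a+b)$-acyclic is $n^{-\omega(1)}$.
\end{theorem}

Deleting vertices outside $C$ preserves thickness and near thickness. We need three more ways to pass to subsets.

\begin{lemma}\label{inherit}
Let $A$ be $a$-ample. The following hold with overwhelming probability, with $\delta$ and $w$ decreased by constant factors in the conclusions.
\begin{enumerate}
\item If $a\ge0$ and $v\in A$, then $A\cap N(v)$ is $(a-1)$-ample. It is (nearly) $(a-1)$-thick if $A$ is (nearly) $a$-thick.
\item Let $D=N[Y]$ for a fixed set $Y$ of bounded size, or let $D$ be $O(p)$-random and independent of~$G$. Then $A\setminus D$ is $a$-ample. It is $a$-thick if $A$ is.
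\item If $a\ge1$, then every $(a-1)$-subset of $A$ has at least $(\kappa+\delta)p^{-1}\log n$ common neighbors in $A\cap C$. In particular $A$ is $(a-1)$-thick if it is nearly $a$-thick.
\end{enumerate}
\end{lemma}
\begin{proof}
Ampleness and (3) are Chernoff bounds for variables of mean $\Omega(n^c)$. Thickness in (1) follows from the definition, applied to cliques containing~$v$. For thickness in (2), fix an $a$-set disjoint from $Y$, expose its edges, and select $\lceil\delta\log n\rceil$ of its common neighbors in $A\cap C$ if possible. Apart from those in $Y$, they fall in $D$ independently with probability $O(p)$. A third of them do so with probability $p^{\Omega(\log n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fine}]
We induct on $a+b$, for all $\delta$ and $w$ at once. By symmetry assume $a\ge0$. Note that $\tH_b(X_b(B))$ is the group of top-dimensional cycles of $X_b(B)$.

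\begin{claim}\label{cover}
Let $B_0$ be $b$-ample and let $Y\subseteq V$ with $|Y|\to\infty$. With overwhelming probability, if $B_0$ is $b$-thick then $\tH_b(X_b(B_0))=\sum_{v\in Y}\tH_b(X_b(B_0\setminus N[v]))$.
\end{claim}
Indeed, a set of at most $b+1$ vertices meets $N[v]$ for all $v\in Y$ with probability at most $((b+1)p)^{|Y|-b-1}=n^{-\omega(1)}$. So the complexes on the right cover $X_b(B_0)$. Intersections of at most $b+2$ of them are $(b-1)$-acyclic by Lemma~\ref{inherit}(2) and induction. Lemma~\ref{nerve} proves the claim.

\smallskip\noindent\emph{The case $a=0$.}
If $b=-1$, goodness gives $A\ne\emptyset$, as required. If $b\ge0$, it gives $|A|\ge\delta\log n$. Lemma~\ref{reduce} applies with $R=\emptyset$, by Lemma~\ref{inherit}(2) and induction. Claim~\ref{cover} with $Y=A$ shows that $\tH_k(K)\to\tH_k(J)$ is zero.

\smallskip\noindent\emph{Reduction to a bound on the yield.}
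Let $a\ge1$. Let $R$ contain half, rounded down, of each of $(A\cap B)\setminus C$ and $A\setminus(B\cup C)$, and use the notation~\eqref{setup}. Then $|R|=\Omega(wp^{-a})$, the sets $A',B'$ are ample with $w$ halved, and $(A',B')$ is good if $(A,B)$ is. By Lemma~\ref{inherit} and induction, with overwhelming probability goodness implies both conditions of Lemma~\ref{reduce}. Put $\gamma=\sqrt w/\log n$. We will show that with overwhelming probability $G[U]$ has the following property:
\begin{equation}\label{goal}
\text{if $(A',B')$ is good and $T$ is $p$-random, then $L(T)$ has yield $\Omega(p^a/\gamma)$ in $J'$.}
\end{equation}
Since $|R|p^a/\gamma=\Omega(\sqrt w\log n)$, Lemmas~\ref{yield} and~\ref{reduce} then finish the induction.

\smallskip\noindent\emph{The coupling.}
Let $\theta<1$ be a constant close to $1$, and define $q=\Theta(p)$ by $(1-\theta p)(1-2q)=1-p$. Fix an integer $t\ge1$ with $ct>b+1$, and put $s=\lceil10t\gamma q^{-a}\rceil$. Independently of $G$ and of each other, choose $\theta p$-random sets $W,W_1,\dots,W_t$ and a $\gamma$-random set~$S$. Given these, form $T_1',\dots,T_s'$ by putting each vertex in each $T_i'$ independently, with probability $q/\gamma$ for vertices of $S$ and $q/(1-\gamma)$ for the others. Each $T_i=W\cup T_i'$ is $p$-random.

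Let $K(W)=J_{a-1,b}(A',B'\setminus W)$, and let $K_0$ consist of its faces $\sigma*\tau$ with $|\sigma\setminus W|\le a-1$. For a clique $\sigma\subseteq A'$ put
\[\cF(\sigma)=\tH_b\bigl(X_b(B'\setminus(W\cup N[\sigma]))\bigr),\qquad Y_\sigma=S\cap A'\cap\Gamma(\sigma).\]
Consider the following events.
\begin{itemize}
\item[(E1)] The images of the $\tH_k(K(W_j))$, $1\le j\le t$, generate $\tH_k(J')$.
\item[(E2)] $K_0$ is $(k-1)$-acyclic.
\item[(E3)] $\cF(\sigma)=\sum_{v\in Y_\sigma}\cF(\sigma\cup\{v\})$ for each $a$-clique $\sigma\subseteq A'$ with $|Y_\sigma|\ge\delta\sqrt w/2$.
\item[(E4)] The groups $\tH_k(L(T_i))$ generate $\tH_k(\bigcup_iL(T_i))$.
\end{itemize}

Call $W$ \emph{rich} if every $(a-1)$-clique in $A'$ has at least $\delta'\log n$ common neighbors in $A'\cap C\cap W$. Choose $\theta$ close enough to $1$ and then $\delta'>0$ small. By~\eqref{tail}, $W$ is then rich with conditional probability $1-o(1)$ whenever $(A',B')$ is good and $A'$ satisfies Lemma~\ref{inherit}(3). If $(A',B')$ is good and $W$ is rich, all sets between $A'\cap W$ and $A'$ are $(a-1)$-thick. With overwhelming probability these sets are also $(a-1)$-ample.

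The probability that $(A',B')$ is good, $W$ is rich, and one of (E2)--(E4) fails is $n^{-\omega(1)}$. For (E2), cover $K_0$ by the complexes $J_{a-1,b}((A'\cap W)\cup Y,B'\setminus W)$ with $Y\subseteq A'$ and $|Y|\le a-1$. This family is closed under intersections, so Lemma~\ref{inherit}(2), induction and Lemma~\ref{nerve} apply. The same reasoning applied to~\eqref{inter} gives (E4). For (E3), expose $W$, $S$ and the edges at $\sigma$, and use Lemma~\ref{inherit}(2) and Claim~\ref{cover}.

Likewise, up to probability $n^{-\omega(1)}$, goodness implies that all intersections of the $K(W_j)$ are $(k-1)$-acyclic and that $\tH_k(K)\to\tH_k(J')$ is onto. Then (E1) holds if the $K(W_j)$ cover~$K$. For any $G$ they fail to do so with probability $O(n^{b+1}p^t)=o(1)$.

By Markov's inequality, it suffices to prove~\eqref{goal} for a fixed $G[U]$ such that $(A',B')$ is good and (E1)--(E4) hold with conditional probability $1-o(1)$.

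\smallskip\noindent\emph{Generators and relations.}
Let $\cA$ be the set of $a$-cliques in~$A'$. For $\sigma\in\cA$, let $K_\sigma$ be the union of $K_0$ and the faces of $K(W)$ with plus side~$\sigma$. Let $M_\sigma$ be the image of $\tH_k(K_\sigma)$ in $\tH_k(J')$.

Assume (E2). For $z\in\cF(\sigma)$, the boundary of $\sigma*z$ is a cycle in $K_0$, so $\sigma*z$ can be completed to a cycle by a chain of~$K_0$. Therefore, if a $k$-cycle is the sum of a chain of $K_0$ and chains $\sigma*z_\sigma$ with $z_\sigma\in\cF(\sigma)$, where $\sigma$ runs over a nonempty family, then its class lies in the sum of the corresponding~$M_\sigma$. Every $k$-cycle of $K(W)$ has the form $\sum_{\sigma\in\cA}\sigma*z_\sigma$ with $z_\sigma\in\cF(\sigma)$. So the image of $\tH_k(K(W))$ is $\sum_{\sigma\in\cA}M_\sigma$.

For $v\in A'\cap\Gamma(\sigma)$ and $z\in\cF(\sigma\cup\{v\})$, the boundary of $(\sigma\cup\{v\})*z$ in $J'$ is a signed sum of $\sigma*z$ and the chains $(\sigma-u+v)*z$ with $u\in\sigma$. Hence for nonempty $Y\subseteq A'\cap\Gamma(\sigma)$,
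\begin{equation}\label{exchange}
\cF(\sigma)=\sum_{v\in Y}\cF(\sigma\cup\{v\})\quad\Longrightarrow\quad M_\sigma\subseteq\sum_{v\in Y}\sum_{u\in\sigma}M_{\sigma-u+v}.
\end{equation}
If $\sigma$ is not heavy, then $b=-1$ and all groups $\cF$ equal~$\Z$. Applying \eqref{exchange} with a single common neighbor of $\sigma$ shows that the $M_\sigma$ with $\sigma$ heavy already generate the image of $\tH_k(K(W))$.

\smallskip\noindent\emph{The yield.}
Fix $\varphi$. Define four subfamilies of~$\cA$:
\begin{align*}
\cA_1&=\{\sigma:\sigma\text{ is heavy}\},&\cA_2&=\{\sigma:|Y_\sigma|\ge\delta\sqrt w/2\},\\
\cA_3&=\{\sigma:\sigma\cap S\ne\emptyset\},&\cA_4&=\{\sigma:K_\sigma\subseteq\textstyle\bigcup_iL(T_i)\}.
\end{align*}
Let $r_j\le r_\varphi(J')$ be the dimension of the span of the $\varphi(M_\sigma)$ with $\sigma\in\cA_j$. By (E2)--(E4) and~\eqref{exchange}, with probability $1-o(1)$ we have
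\begin{equation}\label{chain}
r_1=r_\varphi(K(W)),\qquad r_3\ge r_2,\qquad\sum_ir_\varphi(L(T_i))\ge r_4.
\end{equation}

Given $W$, choose $r_1$ independent vectors from the sets $\varphi(M_\sigma)$ with $\sigma\in\cA_1$. For heavy $\sigma$, the variable $|Y_\sigma|$ is binomial with mean at least $\delta\sqrt w$. So $\sigma\in\cA_2$ with probability at least $1/2$, and $\E r_2\ge\frac12\E r_1$.

Now condition on $W$ and $S$, and let $\sigma\in\cA_3$. Each $T_i'$ contains $\sigma$ with probability at least $q^a/\gamma$. By Chebyshev's inequality, at least $t$ of them do with probability at least $3/4$. Given this, except with probability $O(n^{b+1}(q/\gamma)^t)=o(1)$, every set of at most $b+1$ vertices outside $\sigma$ avoids one of these $t$ sets. Then all faces of $K(W)$ with plus side $\sigma$ lie in $\bigcup_iL(T_i)$. A face of $K_0$ lies in each $L(T_i)$ independently with probability at least $q^{a-1}/2$, and $sq^{a-1}\ge n^c/\log n$. So $K_0$ is covered with overwhelming probability. Thus $\sigma\in\cA_4$ with probability at least $1/2$, and as before $\E r_4\ge\frac12\E r_3$.

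Finally, (E1) gives $\E\, r_\varphi(K(W))\ge(1/t-o(1))r_\varphi(J')$. Combining these estimates with~\eqref{chain} gives
\[s\,\E\, r_\varphi(L(T_1))\ge\Bigl(\frac1{4t}-o(1)\Bigr)r_\varphi(J'),\]
uniformly in~$\varphi$. As $s=O(\gamma p^{-a})$, this is~\eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{sharpZ}(1) and~\ref{sharpX}(1)]
Write $\ell=np^d$. By Section~\ref{sec:vanish} we may assume $\ell\le\log^4n$, so $p\le n^{-1/(2d)}$. The expected number of $d$-cliques is $\Theta(n^{(d+1)/2}\ell^{(d-1)/2})$, and that of smaller cliques is $n^{(d+1)/2-1/d+o(1)}$. Take $\kappa=\frac{d+1}2-\frac1{2d}$. With high probability there are at most $n^\kappa$ cliques with fewer than $d$ vertices.

For Theorem~\ref{sharpZ}, let $V\setminus C$ be a small constant fraction of $V$, so that $|C|p^d\ge(\frac{d+1}2+\frac\epsilon2)\log n$. For small $\delta$ and slowly growing $w$, the set $V$ is $d$-ample, and by~\eqref{tail} it is $d$-thick with high probability. Theorem~\ref{fine} shows that $J_{d,d}(V,V)$ is $2d$-acyclic. The graphs $X_1(V\setminus N[Y])$ with $|Y|\le3$ are $0$-acyclic, by Theorem~\ref{coarse} if $d\ge2$, and by Lemma~\ref{inherit}(2) and Theorem~\ref{fine} if $d=1$. Now apply Lemma~\ref{assemble}.

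For Theorem~\ref{sharpX}, choose $w\to\infty$ with $w\le\log\log n$ and $\ell\ge\ell_d+2w$, and let $|V\setminus C|=\lceil wp^{-d}\rceil$. Again $V$ is $d$-ample for small~$\delta$. The expected number of $d$-cliques with no common neighbor in $C$ is
\[O\bigl(n^{(d+1)/2}\ell^{(d-1)/2}e^{-\ell+w}\bigr)=O(e^{-w}).\]
Let $\sigma,\sigma'$ be two $d$-subsets of a $(d+1)$-clique. The number of vertices of $C$ outside this clique that lie in $\Gamma(\sigma)\cup\Gamma(\sigma')$ is binomial with mean at least $(d+1-o(1))\log n$. By~\eqref{tail}, for small $\delta$ the probability that neither set is heavy is $o(n^{-d-1/2})$. The expected number of $(d+1)$-cliques is $n^{(d+1)/2+o(1)}$, so $V$ is nearly $d$-thick with high probability. Apply Theorem~\ref{fine} with $(a,b)=(d,-1)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{sharpZ}(2) and~\ref{sharpX}(2)]
As in~\cite{Kahle14}, the obstruction comes from maximal cliques. A given $d$-set is a maximal clique with probability $\beta=p^{\binom d2}(1-p^d)^{n-d}$, and in both ranges $\binom nd\beta\to\infty$. Since $np^{d+1}\to0$, two $d$-sets sharing $j<d$ vertices are both maximal cliques with probability at most $(1+o(1))p^{-\binom j2}\beta^2$. Two disjoint $d$-sets are maximal cliques joined by an edge with probability $O(p\beta^2)$. By Chebyshev's and Markov's inequalities, with high probability there are two separated maximal $d$-cliques $\sigma$ and~$\tau$.

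Then $\sigma*\tau=\{u_0,\dots,u_k\}$, with $k=2d-1$, is a maximal face of~$\tZ$. It suffices to find a $k$-cycle in which it has coefficient~$\pm1$. Let $P_j$ be the link of $\{u_0,\dots,u_{j-1}\}$ in $J_{d-1,d-1}(V,V)$. Since $np^{d-1}\ge1/p$, Theorem~\ref{coarse} and a union bound over all faces show that $P_j-u_j$ is $(k-j-1)$-acyclic for $0\le j\le k$. Let $z_{k+1}$ be the empty face. Given a $(k-j-1)$-cycle $z_{j+1}$ of $P_{j+1}$, choose a chain $y$ of $P_j-u_j$ with $\partial y=z_{j+1}$, and put $z_j=u_j*z_{j+1}-y$. Then $z_0$ is the required cycle. For $X$, use the same construction for the face $\sigma$ of $X_{d-1}(V)$.
\end{proof}

\section{The remaining cases}\label{sec:open}

Theorem~\ref{main} does not decide whether $H_{2d+2}(Z)$ vanishes at $\alpha=1/\rho_d$. For $1/(d+1)<\alpha\le1/\rho_d$ we have shown that the reduced homology of $\tZ$ lies in degrees $2d+1$ and $2d+2$, but we have not determined the homotopy type. Also, Theorem~\ref{sharpZ} is less precise than Theorem~\ref{sharpX}. This suggests two questions.
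\begin{itemize}
\item Is $H_{2d+1}(\tZ)$ torsion-free for $1/(d+1)<\alpha\le1/\rho_d$? If so, $\tZ$ is homotopy equivalent to a wedge of spheres of dimensions $2d+1$ and $2d+2$.
\item What is the second-order term of the threshold in Theorem~\ref{sharpZ}?
\end{itemize}

\end{document}
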